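# Sharp smooth fit and regularity of optimal stopping boundaries for elliptic Lévy processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider perpetual optimal stopping of a Lévy process in $\mathbb R^d$ that is elliptic of order $\alpha\in(0,2)$. The Lévy measure may be singular, inhomogeneous and nonsymmetric, and the reward is an arbitrary smooth function. We prove that the optimal modulus of continuity of the gradient of the value function is given by the Wiener–Hopf factors of the one-dimensional projections of the process. The same factors describe the value function at every regular point of the stopping boundary, and near such points the boundary is $C^{1,\gamma}$. In particular, the obstacle problem has $C^{1+\alpha/2}$ solutions for every symmetric Lévy operator with symbol comparable to $|\xi|^\alpha$. The case of stable operators was left open by Ros-Oton and Weidner.

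## 1. Introduction

### 1.1 Results

Let $X$ be a Lévy process in $\mathbb R^d$ with generator
$$\mathcal Av(x)=b\cdot\nabla v(x)+\int\big(v(x+y)-v(x)-1_{|y|\le1}\,y\cdot\nabla v(x)\big)\,\nu(dy).$$
Put $b_\rho=b+\int y\,(1_{|y|\le\rho}-1_{|y|\le1})\,\nu(dy)$. We call $X$ *elliptic of order* $\alpha\in(0,2)$ if, for some $\Lambda\ge1$ and $\rho_0\in(0,1]$,
$$\nu\{|y|>\rho\}\le\Lambda\rho^{-\alpha},\qquad \nu\{y\cdot e>\rho\}\ge\Lambda^{-1}\rho^{-\alpha},\qquad |b_\rho|\le\Lambda\rho^{1-\alpha}\tag{E}$$
for all $\rho\le\rho_0$ and all unit vectors $e$. The measure $\nu$ may be purely atomic. Examples include:

- all symmetric processes with characteristic exponent comparable to $|\xi|^\alpha$ at infinity;
- all strictly stable processes whose spectral measure is not carried by a closed hemisphere;
- normal inverse Gaussian processes, and CGMY processes with $Y\ge1$, with any drift;
- vectors of independent elliptic processes of the same order.

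Let $r\ge0$, and let the reward $g$ satisfy
$$\|g\|:=\|g\|_{W^{2,\infty}}+\operatorname{Lip}(\mathcal Ag)<\infty .$$
This holds if $g$ belongs to a Hölder space $C_b^m$ with $m\ge2$ and $m>1+\alpha$. Define
$$V(x)=\sup_\tau E\big[e^{-r\tau}g(x+X_\tau)\big],\qquad u=V-g,\qquad \Omega=\{u>0\},\qquad\Sigma=\{u=0\},$$
where $\tau$ runs over finite stopping times. Then $\Sigma$ is the stopping region, and $V$ solves the obstacle problem $\min\{(r-\mathcal A)V,\,V-g\}=0$.

For an independent exponential time $T$ of mean one, set
$$W_e(t)=P\Big(\inf_{s\le T}e\cdot X_s>-t\Big),\qquad \omega(t)=\sup_{|e|=1}W_e(t).$$
Thus $W_e$ describes the law of the descending Wiener–Hopf factor of $e\cdot X$. It vanishes for $t\le0$.

**Theorem 1.** *Assume* (E). *There are $C,\gamma>0$, depending only on $d,\alpha,\Lambda,\rho_0$ and an upper bound for $r$, such that the following hold.*

**(a)** *$V\in C^1(\mathbb R^d)$, and $|\nabla V(x)-\nabla V(x')|\le C\|g\|\,\omega(|x-x'|)$ for all $x,x'$.*

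**(b)** *For each $z\in\partial\Omega$ there are a unit vector $n$ and $c_z\in[0,C\|g\|]$ such that*
$$\big|\nabla u(z+x)-c_zW_n(x\cdot n)\,n\big|\le C\|g\|\,|x|^\gamma\,W_n(|x|),\qquad|x|\le1.$$

**(c)** *Call $z$ regular if $c_z>0$. The regular points form a relatively open subset of $\partial\Omega$. Near each of them $\partial\Omega$ is a $C^{1,\gamma}$ graph with normal $n$. At every other point of $\partial\Omega$,*
$$|\nabla u(z+x)|\le C_\beta\|g\|\,|x|^\beta\qquad\text{for every }0<\beta<1\wedge\alpha.$$

**(d)** *The modulus in* (a) *is optimal for every $X$ and every $r>0$. For each $e$ there is a reward with $\|g\|\le C$ such that $|\nabla V(te)-\nabla V(0)|\ge cW_e(t)$ for $0<t\le c$. Here $c>0$ may depend on $r$ but not on $e$.*

**Corollary 2.**

(i) *If $X$ is symmetric and its characteristic exponent satisfies $\Psi(\xi)\asymp|\xi|^\alpha$ for $|\xi|\ge1$, then $W_e(t)\asymp t^{\alpha/2}$ on $[0,1]$. Hence $\|V\|_{C^{1+\alpha/2}}\le C\|g\|$.*

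(ii) *If $X$ is strictly $\alpha$-stable and its spectral measure is not carried by a closed hemisphere, then $W_e(t)\asymp t^{\alpha P(e\cdot X_1<0)}$ on $[0,1]$. Hence $\|V\|_{C^{1+\gamma_*}}\le C\|g\|$ with*
$$\gamma_*=\alpha\min_{|e|=1}P(e\cdot X_1<0).$$

**Corollary 3.** *Assume* (E), *$r>0$, and $Ee^{X^i_1}\le e^r$ for each coordinate $i$. For the perpetual American basket put, with reward $(1-\sum_ie^{x_i})_+$, every point of the exercise boundary is regular. In particular the whole boundary is a $C^{1,\gamma}$ hypersurface.*

### 1.2 Previous results and what is new

Mordecki and Salminen [MS] represented the value of one- and two-sided problems on the line through the Wiener–Hopf factors. This approach was developed in [Su, CST, LY, MO]. Alili and Kyprianou [AK] characterized smooth fit for the perpetual put. These results are one-dimensional and concern stopping sets of prescribed shape. De Angelis and Peskir [DP] proved $C^1$ regularity in any dimension, assuming probabilistic regularity of the unknown boundary.

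For general rewards in $\mathbb R^d$, the best results come from the theory of nonlocal obstacle problems.

- Caffarelli, Salsa and Silvestre [CSS] proved optimal regularity and free boundary regularity for the fractional Laplacian.
- Caffarelli, Ros-Oton and Serra [CRS] and Figalli, Ros-Oton and Serra [FRS] treated homogeneous kernels pointwise comparable to $|y|^{-d-\alpha}$. The paper [FRS] also treats nonsymmetric comparable kernels, with sharp expansions when they are homogeneous.
- Ros-Oton and Weidner [RW2] removed homogeneity for symmetric comparable kernels.
- In [RW1] they removed comparability for symmetric stable kernels with spherical density in $L^p$, $p>d/\alpha$. They left general stable operators, such as $\sum_i(-\partial_{ii})^{\alpha/2}$, as an open problem. The missing step was the classification of blow-ups.
- Grube and Ros-Oton [GR] recently proved boundary regularity for the *linear* Dirichlet problem for all symmetric operators with symbol $\asymp|\xi|^\alpha$.

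Theorem 1 needs no density, pointwise comparability, homogeneity or symmetry. Theorem 12 below supplies the missing classification. Together with Theorem 1 and Corollary 2(i), it solves the problem of [RW1] in the larger class of [GR]. For the Cauchy process with drift $b$, Corollary 2(ii) recovers the exponent $\frac12-\frac1\pi\arctan|b|$ of [FRS]. We do not treat finite horizons, spectrally one-sided processes, or a drift that dominates the jumps.

The blow-up scheme comes from [CRS, FRS]. Deriving boundary Harnack estimates from an "almost positive implies positive" lemma follows [CRS, RS, DS]. The obstruction here is that the Harnack inequality is false under (E). We avoid it by comparing functions only at scales where they are dominated by one function of controlled growth. At such scales, compactness and the strong maximum principle suffice. The second new ingredient is a boundary Harnack estimate with an additive error (Lemma 8). It lets us compare $\nabla u$ directly with $W_n$, although their equations hold in different domains.

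## 2. Linear estimates

Let $\mathcal L$ be the class of generators satisfying (E) for *all* $\rho>0$. After enlarging $\Lambda$, there is $L\in\mathcal L$ such that
$$Lv=\mathcal Av+\int\big(v(\cdot+y)-v\big)\,\mu(dy),\qquad|\mu|(\mathbb R^d)\le C.\tag{1}$$
To construct it, replace $\nu$ on $\{|y|>1\}$ by $|y|^{-d-\alpha}dy$. If $b\ne0$, also add an atom of mass $|b|/2$ at $-2b/|b|$, so that $b_\rho=0$ for $\rho\ge2$.

In Sections 2, 3 and 5, $L$ is any element of $\mathcal L$ and $\nu$ is its Lévy measure. Constants are uniform over $\mathcal L$. The class is invariant under rotations and under the rescaling $L\mapsto L_\rho$ defined by $L_\rho[v(\rho\,\cdot)]=\rho^\alpha(Lv)(\rho\,\cdot)$.

For $0<\beta<1\wedge\alpha$ and $K_0=(2\Lambda^2)^{1/\alpha}$, condition (E) gives
$$\int_{|y|\le\rho}|y|^2d\nu\le C\rho^{2-\alpha},\qquad\int_{|y|>\rho}|y|^\beta d\nu\le C\rho^{\beta-\alpha},\tag{2}$$
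$$\nu\{y\cdot e>\rho,\ |y|\le K_0\rho\}\ge\rho^{-\alpha}/(2\Lambda).\tag{3}$$

Write
$$\|v\|_\beta=\operatorname*{ess\,sup}_x\frac{|v(x)|}{(1\vee|x|)^\beta}.$$
We apply $L$ to functions for which one of these norms is finite. Equations and inequalities are distributional, so they hold pointwise after mollification. We often use that lowering $v$ outside an open set lowers $Lv$ inside it.

**Compactness.** Every sequence $L_j\in\mathcal L$ has a subsequence converging to some $L\in\mathcal L$ in the following sense: $L_jv_j\to Lv$ as distributions whenever $v_j\to v$ as distributions and $\sup_j\|v_j\|_\beta<\infty$.

Indeed, take a vague limit of the $\nu_j$ on $\mathbb R^d\setminus\{0\}$ and a limit of the drifts defined with a continuous truncation. The bounds (2) control very small and very large jumps. Mollifications of the $v_j$ converge in $C^2_{\rm loc}$, which gives the stated convergence. Condition (E) passes to the limit at continuity radii, and then at all radii by right-continuity.

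**Lemma 4 (maximum principles).**

(a) *Let $v$ be continuous with a local minimum at $x$. If $Lv\le k$ near $x$, with $k$ continuous, then $\int(v(x+y)-v(x))\,\nu(dy)\le k(x)$.*

(b) *Let $v\ge0$ in $\mathbb R^d$. Suppose $v$ is continuous and satisfies $Lv\le Cv$ in a connected open set $O$. Then $v>0$ in $O$ or $v\equiv0$ in $O$.*

*For bounded $v$, both statements also hold for $\mathcal A$.*

*Proof.* (a) Add a small bounded smooth function to make the minimum strict. The mollifications then have minima, over a fixed ball, at points tending to $x$. At these points the gradient vanishes and jumps of small size $|y|\le s$ contribute nonnegatively. Discard those jumps and remove the mollification and the perturbation. Then let $s\downarrow0$, using monotone convergence.

(b) Otherwise there is a ball on which $v>0$ with a boundary point $x\in O$ where $v(x)=0$. Let $\chi\in C_c(O;[0,1])$ equal one near $x$. Part (a) for $\chi v$ gives $\int(\chi v)(x+y)\,\nu(dy)\le0$. But (3), with $e$ the inner normal and $\rho$ small, gives positive mass to small jumps from $x$ into the ball. ∎

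**Lemma 5 (interior estimate).** *Let $0<\beta<1\wedge\alpha$. If $\|v\|_\beta\le1$ and $|Lv|\le1$ in $B_1$, then $[v]_{C^\beta(B_{1/4})}\le C$.*

*Proof.* By mollification we may assume that $v$ is smooth and the equation holds in $B_{3/4}$. Let $Y$ be the process generated by $L$, with semigroup $P_t$, and let $Y_t^*=\sup_{s\le t}|Y_s|$.

Remove from $Y$ the jumps larger than one. By (3), the exponent of the remaining process has real part at least $c|\xi|^\alpha$ for $|\xi|\ge1$. Its derivatives have uniform polynomial bounds. So at time one it has a Schwartz density, with uniform bounds. The removed part has a bounded moment of order $\beta$.

Put $s=t^{1/\alpha}$. By Doob's inequality and scaling, $Y_t$ has a density $p_t$, and
$$E(Y_t^*)^\beta\le Cs^\beta,\qquad\int|\nabla p_t(y)|\,(s+|y|)^\beta dy\le Cs^{\beta-1}.$$
For $t\le1$, Dynkin's formula at the exit time of $B_{3/4}$ gives, on $B_{1/2}$,
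$$|P_tv-v|\le t+CE\big[(1+Y_t^*)^\beta;\,Y_t^*\ge\tfrac14\big]\le Cs^\beta.$$
Together with the growth bound, this yields $|(P_tv-v)(x+y)|\le C(s+|y|)^\beta$ for $x\in B_{1/4}$ and all $y$. Hence, on $B_{1/4}$,
$$|\nabla(P_{2t}v-P_tv)|=|\nabla P_t(P_tv-v)|\le Cs^{\beta-1}.$$
Since $|\nabla P_1v|\le C$ there, summation gives $|\nabla P_tv|\le Cs^{\beta-1}$ for dyadic $t$. Thus $|v(x)-v(x')|\le Cs^\beta+Cs^{\beta-1}|x-x'|$. Take $s\asymp|x-x'|$. ∎

**Lemma 6 (barriers).** *There are $0<\gamma_0<\gamma_1<1\wedge\alpha$ and $c,c_1,\varepsilon_1>0$ with the following properties.*

(a) *In $\{x\cdot e>0\}$,*
$$L(x\cdot e)_+^{\gamma_0}\le-c(x\cdot e)^{\gamma_0-\alpha},\qquad L(x\cdot e)_+^{\gamma_1}\ge c(x\cdot e)^{\gamma_1-\alpha}.$$

*Let $P$ be continuous and nondecreasing, with $P=0$ on $(-\infty,0]$ and $P(1)=1$. Let $\Pi=\{0<x\cdot e<1\}$.*

(b) *If $L[(P\wedge1)(x\cdot e)]\le\varepsilon_1$ in $\Pi$, then $P(t)\ge c_1t^{\gamma_1}$ on $[0,1]$.*

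(c) *If $\|P\|_{\gamma_1}\le C_0$ and $L[P(x\cdot e)]\ge-C_0$ in $\Pi$, then $P(t)\le C(C_0)\,t^{\gamma_0}$ on $[0,1]$.*

*Proof.* (a) By scaling, it suffices to estimate the value at $x\cdot e=1$, which is
$$J(p)=p\,b_{1/2}\cdot e+\int\big((1+y\cdot e)_+^p-1-p\,y\cdot e\,1_{|y|\le1/2}\big)\,\nu(dy).$$
For small $p$ we have $J(p)\le Cp-\nu\{y\cdot e<-1\}\le-c$.

If $\alpha\le1$, then
$$J(p)\ge-C+p\int_1^\infty t^{p-1}\nu\{y\cdot e>t\}\,dt\ge-C+\frac{p}{\Lambda(\alpha-p)},$$
which is large for $p$ near $\alpha$.

If $\alpha>1$, then $b_\rho\to0$ as $\rho\to\infty$, so $L$ annihilates linear functions. Therefore $J(1)=\int(1+y\cdot e)_-\,d\nu\ge\nu\{y\cdot e<-2\}\ge c$. Also $|J'|\le C$ on $[\frac12,1]$, so $J(p)\ge c/2$ for $p$ near $1$.

(b) Let $\phi(t)=(t_+/N\wedge1)^{\gamma_1}$. By (a) and (2), $L[\phi(x\cdot e)]\ge N^{-\gamma_1}(c-CN^{\gamma_1-\alpha})$ in $\Pi$. Fix $N$ so that this number is positive, and call it $2\varepsilon_1$. The function $P\wedge1-\phi$ is nonnegative outside $(0,1)$. By Lemma 4(a) it has no negative minimum.

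(c) By (2), $L[(P\wedge P(2))(x\cdot e)]\ge-C$ in $\Pi$. Apply Lemma 4(a) in the same way to $C't_+^{\gamma_0}-P\wedge P(2)$, with $C'$ large. ∎

From now on we fix exponents
$$\gamma_1<\beta<\beta'<1\wedge\alpha,$$
and constants may depend on them.

## 3. Positivity and a boundary Harnack estimate

Put $K=2K_0+1$ and
$$O_e=\{x\cdot e>\tfrac12,\ |x|<2K\},\qquad\Gamma_e=\{x\cdot e>|x|/(4K)\}\supset O_e.$$

**Lemma 7 (positivity).** *For each $\kappa>0$ there is $\delta>0$ with the following property. If $v$ is continuous and*
$$\|v\|_{\beta'}\le\kappa^{-1},\quad v(e)\ge\kappa,\quad\|v_-\|_{\beta'}\le\delta,\quad|Lv|\le\delta\ \text{ in }O_e\cup(B_1\cap\{v<0\}),$$
*then $v\ge0$ in $B_{1/4}$.*

*Proof.* Suppose $v_j,L_j$ are counterexamples with $\delta_j\to0$. By rotation, $e$ is fixed. Along a subsequence, $L_j\to L$, and $v_j\to v$ as distributions and, by Lemma 5, locally uniformly in $O_e$. Then $v\ge0$, $Lv=0$ in $O_e$, and $v(e)\ge\kappa$. By Lemma 4(b), $v>0$ in $O_e$. Hence, for large $j$,
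$$v_j\ge c>0\quad\text{on }A=\{x\cdot e\ge1,\ |x|\le K\}.$$

Take a smooth $\zeta$ with values in $[0,1]$, equal to $0$ on $B_{1/4}$ and to $1$ outside $B_{1/2}$. The function $f=v_j+\delta_j\zeta$ is nonnegative on $B_1\setminus B_{1/2}$ and negative somewhere in $B_{1/4}$. It attains its minimum over $B_1$ at some $x\in B_{1/2}$ with $v_j(x)<0$. Lemma 4(a) gives
$$\int\big(f(x+y)-f(x)\big)\,\nu_j(dy)\le C\delta_j.$$
The integrand is nonnegative if $x+y\in B_1$, and at least $c$ if $x+y\in A$. For all other $y$ we have $|y|\ge\frac12$, and the integrand is at least $-\delta_j(2|y|)^{\beta'}$. By (3) with $\rho=2$, $\nu_j(A-x)\ge c'$. Thus $cc'\le C\delta_j$, a contradiction. ∎

**Lemma 8 (boundary Harnack with an additive error).** *Let $D$ be open with $\Gamma_e\cap B_1\subset D\subset B_1$. Let $F,G$ be continuous on $\mathbb R^d$, and let $\sigma\ge0$. Assume:*

1. *$|LF|,|LG|\le C_0$ in $D$;*
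2. *$G\ge0$ in $B_1$, while $G=0$ and $|F|\le\sigma$ in $B_1\setminus D$;*
3. *$G(e)=1$, $\|F\|_\beta\le C_0$, and $\|G(\rho\,\cdot)\|_\beta\le C_0G(\rho e)$ for all $\rho\le1$.*

*Then there is $q$ with $|q|\le C$ such that*
$$|F-qG|\le C\big(|x|^\gamma G+\sigma\big)\quad\text{in }B_{s_0}.$$
*The constants $C$, $\gamma\in(0,1)$ and $s_0\in(0,\frac14]$ depend only on $C_0$ and the fixed parameters.*

*Proof.* We may assume $\sigma\le C_0$. Put $m(\rho)=G(\rho e)$ and $v^\rho=v(\rho\,\cdot)/m(\rho)$. Assumption 3 gives $m(\rho)\ge\rho^\beta/C_0$. Hence
$$|L_\rho F^\rho|+|L_\rho G^\rho|\le C\rho^{\alpha-\beta}\ \text{ in }D/\rho,\qquad\|G^\rho_-\|_{\beta'}\le C_0\rho^{\beta'-\beta}.$$
Fix a small $\rho$ and then a small $c$. Lemma 7, applied to $(G+c(\sigma\pm F))^\rho$, gives $|F|\le G/c+\sigma$ in $B_{s_0}$, where $s_0=\rho/4$.

Let $\eta,\theta\in(0,\frac14)$, to be chosen. Define $\gamma$ by $1-\theta=\eta^\gamma$, and require $\gamma\le\lambda:=(\beta'-\beta)/2$. Set $s_k=s_0\eta^k$ and $l_k=(2/c)(1-\theta)^k$. We construct nested intervals $[a_k,b_k]$ of length $l_k$, starting from $[-1/c,1/c]$, such that
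$$a_kG-\sigma\le F\le b_kG+\sigma\quad\text{in }B_{s_k}.\tag{4}$$

Suppose this has been done up to $k$, and put $\rho=4s_{k+1}$. If $\sigma>l_km(\rho)$, stop. Otherwise consider
$$\frac{F-a_kG+\sigma}{l_k}\qquad\text{and}\qquad\frac{b_kG-F+\sigma}{l_k}.$$
Both are nonnegative in $B_{s_k}$ and in $B_1\setminus D$, and their sum is at least $G$. So one of them, call it $v$, satisfies $v^\rho(e)\ge\frac12$.

We now bound $v$. In $B_{s_j}$, $j\le k$, inequality (4) gives $|v|\le(l_j/l_k)G+2m(\rho)$, and $l_j/l_k=(s_j/s_k)^\gamma\le2(s_{j+1}/s_k)^\gamma$. Outside $B_{s_0}$,
$$|v|\le C|x|^\beta/l_k\le Cm(\rho)(|x|/\rho)^{\beta+\gamma}.$$
Consequently $|v^\rho(x)|\le C_1(1\vee|x|)^{\beta+\gamma}$, with $C_1$ independent of $k,\eta,\theta$. Since $v^\rho\ge0$ in $B_{1/(4\eta)}$ and $l_k\ge\rho^\gamma$, we obtain
$$\|v^\rho\|_{\beta'}\le C_1,\qquad\|v_-^\rho\|_{\beta'}\le C\eta^\lambda,\qquad|L_\rho v^\rho|\le C\rho^{\alpha-\beta-\gamma}\le C\eta^\lambda\ \text{ in }D/\rho.$$
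Choose first $\eta$ and then $\theta$ small, independently of $k$. Lemma 7 applies to $(v-\theta G)^\rho$ and gives $v\ge\theta G$ in $B_{s_{k+1}}$. We may therefore raise $a_k$, or lower $b_k$, by $\theta l_k$. This gives (4) for $k+1$.

Let $q$ belong to all the intervals constructed. For every index $j$ reached, $|F-qG|\le l_jG+\sigma$ in $B_{s_j}$, and $l_j\le C|x|^\gamma$ when $|x|\ge s_{j+1}$. If the construction stops at $k$, then $l_kG\le Cl_km(4s_{k+1})\le C\sigma$ in $B_{s_k}$. The estimate follows in both cases. ∎

## 4. The value function and the Wiener–Hopf factors

In this section $L$ is the operator in (1).

We use the following standard fact. Let $v$ be bounded and uniformly continuous. If $e^{-rt}v(x+X_t)$ is a supermartingale for every $x$, then $(\mathcal A-r)v\le0$. If it is a martingale up to the exit time of a ball, then $(\mathcal A-r)v=0$ in that ball.

To see this, note that $t^{-1}(e^{-rt}Ev(\cdot+X_t)-v)\to(\mathcal A-r)v$ as distributions. In the second case the quotient tends to zero locally uniformly in the ball. This follows from the strong Markov property, because the probability of exiting before time $t$ is $O(t)$.

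**Definition.** For $\varepsilon\ge0$, an *$\varepsilon$-solution* for an operator $L\in\mathcal L$ is a locally Lipschitz function $u\ge0$ with $\|\nabla u\|_\beta<\infty$ and $D^2u\ge-\varepsilon I$, such that
$$L\big(u-u(\cdot+h)\big)\ge-\varepsilon|h|\quad\text{in }\{u>0\},\quad\text{for all }h\in\mathbb R^d.\tag{5}$$

Letting $h\to0$ in opposite directions gives $|L\partial_au|\le\varepsilon|a|$ in $\{u>0\}$ for every vector $a$.

**Lemma 9.** *After division by $C\|g\|$, the function $u=V-g$ is a $1$-solution with $|\nabla u|\le1$.*

*Proof.* Each function $x\mapsto E[e^{-r\tau}g(x+X_\tau)]$ has first and second derivatives bounded by $C\|g\|$. Hence $V$ and $u$ are Lipschitz and semiconvex with constant $C\|g\|$.

By the general theory of optimal stopping [Sh, Chapter 3], $e^{-rt}V(x+X_t)$ is a supermartingale. For each $\eta>0$ it is a martingale until the process enters $\{u\le\eta\}$. So $(\mathcal A-r)V\le0$, with equality in $\Omega$. By (1), $Lu\le f$, with equality in $\Omega$, where
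$$f=rV-\mathcal Ag+\int\big(u(\cdot+y)-u\big)\,\mu(dy).$$
Since $\operatorname{Lip}f\le C\|g\|$, inequality (5) follows. ∎

**Lemma 10.** *Each $W=W_e$ is continuous, and $0\le W(t+s)-W(t)\le W(s)$ for $t\in\mathbb R$ and $s\ge0$. Moreover $W(1)\ge c$, $|L[W(x\cdot e)]|\le C$ in $\{x\cdot e>0\}$, and*
$$c\,(t/s)^{\gamma_1}\le\frac{W(t)}{W(s)}\le C\,(t/s)^{\gamma_0},\qquad0<t\le s\le1.\tag{6}$$

*Proof.* The increment bound follows from the strong Markov property when $e\cdot X$ enters $(-\infty,-t]$, and from the lack of memory of $T$.

Let $\rho\le\rho_0$ and $t=\theta\rho^\alpha$, with $\theta$ small and fixed. By (E) and Doob's inequality, $X$ with its jumps larger than $\rho$ removed stays in $B_{\rho/2}$ up to time $t$ with probability at least $\frac12$. Independently of this, each of the following events has probability at least $c$:

- no larger jump occurs before $t$;
- exactly one larger jump $y$ occurs before $t$, and $y\cdot e<-\rho$.

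The first event gives $W(\rho)\ge c\rho^\alpha$. The second gives $P(e\cdot X_t<0)\ge c$ for all small $t$. By Blumenthal's zero-one law, $W(0+)=0$. So $W$ is continuous.

Let $w(x)=W(x\cdot e)$. Then $1-w(x)=E_xe^{-\tau}$, where $\tau$ is the exit time of $\{x\cdot e>0\}$. Thus $\mathcal Aw=w-1\in[-1,0]$ in this half-space, and (1) bounds $Lw$.

Put $P=W(s\,\cdot)/W(s)$. We have $\mathcal A(w\wedge W(s))\le0$ in $\{0<x\cdot e<s\}$. So (1) gives $L_s[(P\wedge1)(x\cdot e)]\le Cs^\alpha$ in $\Pi$. For small $s$, Lemma 6(b) gives the lower bound in (6). It extends to all $s\le1$ because $c\rho^\alpha\le W(\rho)\le1$.

It follows that $\|P\|_{\gamma_1}\le C$ and $|L_s[P(x\cdot e)]|\le Cs^\alpha/W(s)\le C$ in $\Pi$. Lemma 6(c) gives the upper bound. ∎

## 5. Smooth fit and the classification of convex solutions

Suppose $u_j$ are $\varepsilon_j$-solutions for operators $L_j$, with $\varepsilon_j\to0$, $u_j(0)=0$ and $\|\nabla u_j\|_\beta\le C$. By compactness, a subsequence converges locally uniformly to a $0$-solution for a limit operator.

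**Lemma 11.** *Every $\varepsilon$-solution is $C^1$, with $\nabla u=0$ on $\{u=0\}$. In the limit just described, the gradients converge in the norm $\|\cdot\|_{\beta'}$.*

*Proof.* In $\{u>0\}$, use Lemma 5. If $u(z)=0$, then $u(z+\rho\,\cdot)/\rho$ converges as $\rho\to0$ to the directional derivative $p$ of $u$ at $z$. This is a convex, positively homogeneous $0$-solution.

Suppose $m=\max_{|x|=1}p=p(e)>0$. Then $p$ is $m$-Lipschitz, so $p-p(\cdot-e)$ attains its global maximum $m$ at $e\in\{p>0\}$. By (5) and Lemma 4(a), $p(e+y)-p(y)=m$ for $\nu$-almost every $y$, where $\nu$ belongs to the limit operator.

Choose such a $y$ with $y\cdot e<-1$, and a subgradient $q$ of $p$ at $e+y$. Then $|q|\le m\le q\cdot e$, so $q=me$. By homogeneity $p(e+y)=q\cdot(e+y)<0$, which is impossible. Hence $p=0$.

So $u$ is differentiable everywhere, and semiconvexity makes it $C^1$. When convex functions converge to a $C^1$ function, their gradients converge locally uniformly. Apply this to $u_j+\varepsilon_j|x|^2/2$ and use $\beta<\beta'$. ∎

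**Theorem 12.** *Let $u\not\equiv0$ be a $0$-solution that vanishes somewhere. Then $\nabla u(x)=P(x\cdot e)\,e$ for a unit vector $e$ and a continuous nondecreasing $P\ge0$ whose zero set is a half-line $(-\infty,a]$.*

*Proof.* The set $\Sigma=\{u=0\}$ is closed and convex. Translate so that $0\in\partial\Sigma$, and choose $e$ with $\Sigma\subset\{x\cdot e\le0\}$. As $R\to\infty$, the sets $\Sigma/R$ decrease to the recession cone $\mathcal C$ of $\Sigma$.

Let $M(R)=\max_{\overline B_R}|\nabla u|$. Choose $R_j\ge j$ with $R_j^{-\beta}M(R_j)\ge\frac12\sup_{R\ge j}R^{-\beta}M(R)$, and set
$$u_j=\frac{u(R_j\,\cdot)}{R_jM(R_j)}.$$
Then $\|\nabla u_j\|_\beta\le2$. A subsequence converges to a $0$-solution $U$ for some operator $L_\infty$, with $\nabla U(0)=0$ and $\max_{\overline B_1}|\nabla U|=1$. Moreover, for every $h$,
$$L_\infty\big(U-U(\cdot+h)\big)\ge0\quad\text{in }\mathbb R^d\setminus\mathcal C.\tag{7}$$

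*Step 1: $\mathcal C$ has interior points.* Suppose not, so that $\mathcal C$ is Lebesgue null. Applying (7) with $h$ and $-h$ shows that $L_\infty(U-U(\cdot+h))$ is supported in the null set $\mathcal C\cup(\mathcal C-h)$. We claim that this distribution is a locally bounded function.

Write $L_\infty=L'+L''$, where $L''$ contains the jumps larger than one. The function $L''(U-U(\cdot+h))$ is locally bounded, uniformly for bounded $h$. Let $f_\epsilon$ be a mollification of $L'U$. By convexity, $f_\epsilon\ge-C_R$ in $B_R$.

Fix a ball $B$ whose closure misses $\mathcal C$. By (7), $f_\epsilon(y)\le f_\epsilon(x)+C_R$ for $x\in B$ and $y\in B_R$. Averaging in $x$ against a fixed smooth probability density supported in $B$ gives $f_\epsilon\le C_R'$ in $B_R$. Thus $L'U\in L^\infty_{\rm loc}$, and the claim follows.

Hence $L_\infty\nabla U=0$ in all of $\mathbb R^d$. Lemma 5 with exponent $\beta'$, applied at scale $R$, gives $[\nabla U]_{C^{\beta'}(B_{R/4})}\le CR^{\beta-\beta'}\to0$. So $\nabla U\equiv\nabla U(0)=0$, a contradiction.

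*Step 2: the derivatives of $u$ are proportional.* Choose $\xi$ with $-\xi\in\operatorname{int}\mathcal C$. Then $\xi\cdot e>0$. By convexity $u$ is nonincreasing in all directions of $\mathcal C$, so $G=\partial_\xi u$ satisfies $|\nabla u|\le CG$.

The same inequality holds for $U$. So $\partial_\xi U$ is nonnegative and not identically zero. It is nondecreasing along $\xi$, so it is positive somewhere in $\{x\cdot e>0\}$. By (7) and Lemma 4(b), $\partial_\xi U(e)>0$.

Suppose some ratio $\partial_iu/G$ is not constant on $\{G>0\}$. Let $q_1<q_2$ be its infimum and supremum. The functions $\partial_iu-q_1G$ and $q_2G-\partial_iu$ are nonnegative directional derivatives of $u$, with sum $(q_2-q_1)G$. So one of them, say $\partial_{\xi'}u$, satisfies $\partial_{\xi'}U(e)>0$.

Consider $v_j=\partial_{\xi'}u_j-\theta\,\partial_\xi u_j$. It satisfies $L_{R_j}v_j=0$ in $\{u_j>0\}\supset O_e$ and vanishes elsewhere. Also $\|v_j\|_{\beta'}\le C$ and $\|(v_j)_-\|_{\beta'}\le C\theta$. For a small fixed $\theta>0$ and all large $j$, $v_j(e)\ge\frac12\partial_{\xi'}U(e)$ and Lemma 7 applies. It gives $\partial_{\xi'}u\ge\theta G$ in $B_{R_j/4}$, and hence everywhere. This contradicts the definition of $q_1$ or $q_2$.

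Thus $\nabla u$ is $G$ times a fixed vector. The statement follows from convexity and Lemma 11. ∎

## 6. Proof of Theorem 1

By Lemma 9, we may assume that $u$ is a $1$-solution with $|\nabla u|\le1$. Translate a given point $z\in\partial\Omega$ to the origin. Put
$$M(\rho)=\max_{\overline B_\rho}|\nabla u|,\qquad S(\rho)=\max_{R\ge\rho}R^{-\beta}M(R),\qquad u_\rho=\frac{u(\rho\,\cdot)}{\rho M(\rho)}.$$
The function $S$ is continuous and nonincreasing, and $S(1)\le1$. Call $\rho\le1$ *critical* if $S(\rho)=\rho^{-\beta}M(\rho)$. For critical $\rho$, the function $u_\rho$ is a $1/S(\rho)$-solution for $L_\rho$, and $\|\nabla u_\rho\|_\beta=1$.

We will use an elementary observation. Suppose that
$$|\nabla u-(\partial_eu)e|\le\delta\,\partial_eu\quad\text{in }B_R.\tag{8}$$
Then, in $B_R$, $u$ is nondecreasing in every direction $a$ with $a\cdot e\ge\delta|a|$. Since $0\in\partial\Omega$,
$$\{x\cdot e>\delta|x|\}\cap B_R\subset\Omega,\qquad\{x\cdot e\le-\delta|x|\}\cap B_R\subset\Sigma.\tag{9}$$

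### Step 1. Flatness at a critical scale

**Claim.** *For each $\varepsilon\in(0,1)$ there is $S_0\ge2$, independent of $u$ and $L$, with the following property. If $\rho$ is critical and $S(\rho)\ge S_0$, then for some unit vector $e$, in $B_{1/\varepsilon}$,*
$$|\nabla u_\rho-(\partial_eu_\rho)e|\le\varepsilon\,\partial_eu_\rho,\qquad\partial_eu_\rho\ge c_1\big((x\cdot e)_+\wedge1\big)^{\gamma_1}-\varepsilon.\tag{10}$$

Otherwise, take a sequence $u_j$ of rescaled counterexamples with $S\to\infty$. By Lemma 11 and Theorem 12, along a subsequence $\nabla u_j\to P(x\cdot e)e$ in $\|\cdot\|_{\beta'}$. Here $P(1)=1$ and $\{P=0\}=(-\infty,a]$ with $0\le a<1$.

For $\xi\perp e$ with $|\xi|\le1$, let
$$v_j(x)=(\varepsilon\,\partial_eu_j-\partial_\xi u_j)(4x/\varepsilon).$$
These functions converge in $\|\cdot\|_{\beta'}$, uniformly in $\xi$, to a nonnegative function whose value at $e$ is at least $\varepsilon$. For large $j$, $u_j(4x/\varepsilon)>0$ on $O_e\cup\{v_j<0\}$. On that set $v_j$ solves an equation with right side tending uniformly to zero. Lemma 7 gives the first inequality in (10) for large $j$.

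By (9), the cone $\{x\cdot e>\varepsilon|x|\}\cap B_1$ then lies in $\{u_j>0\}$. So $P(x\cdot e)$ is harmonic for the limit operator in this cone, and Lemma 4(b) forces $a=0$. Lemma 6(b) now gives $P(t)\ge c_1(t_+\wedge1)^{\gamma_1}$. Thus the second inequality in (10) also holds for large $j$. This proves the claim.

### Step 2. Flatness persists at all smaller scales

Fix $t_0<\frac12$ with $c_1t_0^{\gamma_1}\ge4t_0^\beta$. Then fix $\varepsilon<\min\{t_0/2,\,c_1/2,\,1/(16K)\}$ and the corresponding $S_0$.

If $S\le S_0$ everywhere, then
$$|\nabla u(x)|\le S_0|x|^\beta.\tag{11}$$
By (6), statement (b) holds with $c_z=0$, any $n$, and any $\gamma\le\beta-\gamma_1$.

Otherwise there is a critical $\rho_*<1$ with $S(\rho_*)=S_0$. We assume this until the end of Step 4.

Let $\rho$ be critical with $S(\rho)\ge S_0$. By (10), $M(t_0\rho)\ge2t_0^\beta M(\rho)$. Hence
$$S(t_0\rho)\ge2S(\rho)>2^\beta S(\rho)\ge S(\rho/2).$$
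So there is another critical radius in $[t_0\rho,\rho/2)$, and $S\ge S_0$ there. Iterating, we obtain critical radii $\rho_*\lambda_k$, with $\lambda_0=1$ and $t_0\le\lambda_{k+1}/\lambda_k<\frac12$.

Let $e_k$ be the corresponding directions in (10), and put $e=e_0$. Arbitrarily near $0$ there are points where $\nabla u\ne0$. There the gradient makes an angle at most $\varepsilon$ with both $e$ and $e_k$. Hence $e\cdot e_k\ge\frac12$.

Put $\tilde u=u_{\rho_*}$, $\tilde\Omega=\{\tilde u>0\}$ and $G=\partial_e\tilde u$. Given $\rho\le1$, choose $k$ with $2\le\rho/\lambda_k\le2/t_0$. By (10) at scales $k$ and $0$,
$$G(\rho e)\ge c\,|\nabla\tilde u(\rho e)|\ge c\max_{\overline B_{\lambda_k}}|\nabla\tilde u|.$$
Since $\rho_*\lambda_k$ is critical, this gives
$$\|(\nabla\tilde u)(\rho\,\cdot)\|_\beta\le CG(\rho e),\qquad c\rho^\beta\le G(\rho e)\le1,\qquad0<\rho\le1.\tag{12}$$

### Step 3. The direction of the gradient converges

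By (9) and (10), $\Gamma_e\cap B_1\subset\tilde\Omega$. By (12), Lemma 8 applies to $\partial_i\tilde u/G(e)$ and $G/G(e)$, with $D=\tilde\Omega\cap B_1$ and $\sigma=0$. We obtain a vector $\xi$ and an exponent $\gamma_2>0$ such that
$$|\nabla\tilde u-G\xi|\le C|x|^{\gamma_2}G\quad\text{in }B_{s_0}.\tag{13}$$
Letting $x\to0$ through points where $G>0$ shows that $\xi\cdot e=1$ and $|\xi-e|\le\varepsilon$.

Put $n=\xi/|\xi|$. For small $\rho$, (8) holds for $\tilde u$ in $B_\rho$, with direction $n$ and $\delta=C\rho^{\gamma_2}$. By (9), the set $D_\rho=(\tilde\Omega/\rho)\cap B_1$ satisfies
$$\{x\cdot n>\delta\}\cap B_1\subset D_\rho\subset\{x\cdot n>-\delta\}.\tag{14}$$

### Step 4. Comparison with the Wiener–Hopf factor

Let $\widetilde W(t)=W_n(\rho_*t)/W_n(\rho_*)$. For small $\rho$, with $\delta$ as in (14), define
$$F(x)=\frac{\widetilde W(\rho(x\cdot n+\delta))}{\widetilde W(\rho)},\qquad H(x)=\frac{G(\rho x)}{G(\rho e)},\qquad\sigma=C\rho^{\gamma_0\gamma_2}.$$
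Lemma 10, (12) and (14) give the following facts.

- $F\ge0$, $F(e)\ge c$ and $\|F\|_\beta\le C$.
- $F\le\sigma$ in $B_1\setminus D_\rho$, and $|F-\widetilde W(\rho\,x\cdot n)/\widetilde W(\rho)|\le\sigma$ everywhere.
- $|L_{\rho\rho_*}F|+|L_{\rho\rho_*}H|\le C\rho^{\alpha-\beta}$ in $D_\rho\cup O_e$. Here we use $O_e\subset\{x\cdot n>0\}$, which follows from the choice of $\varepsilon$.
- $H$ satisfies the assumptions on $G$ in Lemma 8, uniformly in $\rho$.

Lemma 7, applied to $F-\theta H$ with a small fixed $\theta$, gives $H\le CF$ in $B_{1/4}$. Lemma 8 then gives a number $q=q(\rho)$ and a fixed $\gamma_3\in(0,1)$ such that, in a fixed ball,
$$|F-qH|\le C\big(|x|^{\gamma_3}F+\sigma\big).$$

Restrict this to $|x|\le s:=\rho^{\gamma_0\gamma_2/2}$. By (6),
$$\sigma\le Cs^2\le Cs^{\gamma_3}\,\widetilde W(\rho s)/\widetilde W(\rho).$$
Write $R=\rho s$. We have found constants $R_1,\gamma>0$ such that for every $R\le R_1$ there is a number $Q(R)$ with
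$$|\widetilde W(x\cdot n)-Q(R)G(x)|\le CR^\gamma\,\widetilde W(R),\qquad|x|\le R.\tag{15}$$
We decrease $\gamma$ so that $\gamma\le\min\{\gamma_2,\beta-\gamma_1\}$.

Let $k(R)=G(Rn)/\widetilde W(R)$. Evaluating (15) at $R'n$, for $R'\in[R/2,R]$, gives $Q(R)k(R')=1+O(R^\gamma)$. After decreasing $R_1$, it follows that $k>0$ and $k(R')/k(R)=1+O(R^\gamma)$. These errors are summable over dyadic scales. Therefore
$$k(R)=k_0\big(1+O(R^\gamma)\big),\qquad0<k_0\le Ck(R_1)\le C,\qquad Q(R)k_0=1+O(R^\gamma).$$
Combining (13) with (15) at $R=|x|$, we obtain
$$\big|\nabla\tilde u(x)-k_0|\xi|\,\widetilde W(x\cdot n)\,n\big|\le C|x|^\gamma\,\widetilde W(|x|).\tag{16}$$
After enlarging $C$, this holds for all $|x|\le1$.

We now scale back. Since $M(\rho_*)=S_0\rho_*^\beta$, (6) gives
$$\frac{M(\rho_*)}{W_n(\rho_*)}\le C\rho_*^{\beta-\gamma_1}\le C\rho_*^\gamma.$$
Set $c_z=k_0|\xi|\,M(\rho_*)/W_n(\rho_*)$, so that $0<c_z\le C\rho_*^\gamma$. Then (16) gives (b) for $|x|\le\rho_*$. For $\rho_*\le|x|\le1$ we have $|\nabla u(x)|\le S_0|x|^\beta$. So both $|\nabla u(x)|$ and $c_zW_n(|x|)$ are at most $C|x|^\gamma W_n(|x|)$. This proves (b).

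### Step 5. Proof of (c)

Write $S_z$ for the function $S$ centred at $z$. We have shown that $z$ is regular exactly when $S_z(\rho)>S_0$ for some $\rho$. Since $S_z(\rho)$ is lower semicontinuous in $z$, the regular points form a relatively open set, on which $\rho_*(z)$ is locally bounded below.

Near a regular point, the cone of monotonicity in (10) shows that $\partial\Omega$ is a Lipschitz graph. By (14), it has normal $n(z)$ at each nearby point $z$. By (13), with a locally uniform constant,
$$\Big|\frac{\nabla u(x)}{|\nabla u(x)|}-n(z)\Big|\le C|x-z|^\gamma$$
for $x$ near $z$ with $\nabla u(x)\ne0$. Letting $x\to z'\in\partial\Omega$ gives $|n(z')-n(z)|\le C|z'-z|^\gamma$. So the graph is $C^{1,\gamma}$.

The dichotomy above holds for every $\beta\in(\gamma_1,1\wedge\alpha)$. An expansion with $c_z>0$ implies $|\nabla u(z+tn)|\ge ct^{\gamma_1}$ for small $t$, which is incompatible with (11) for any such $\beta$. Hence regularity does not depend on $\beta$. At nonregular points (11) therefore holds for all these $\beta$, and smaller exponents follow from $|\nabla u|\le1$.

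### Step 6. Proof of (a)

By Lemma 10, $\omega(\lambda t)\le C\lambda^{\gamma_1}\omega(t)$ for $\lambda\ge1$, and $\omega(t)\ge c(t\wedge1)^{\gamma_1}$. Let $\delta(x)=1\wedge\operatorname{dist}(x,\Sigma)$. By (b) and $|\nabla u|\le1$,
$$|\nabla u(x)|\le C\omega(\delta(x)).$$
If $|x-x'|\ge\delta(x)/4$, this bounds both gradients by $C\omega(|x-x'|)$.

Otherwise put $\delta=\delta(x)$ and $v=\nabla u(x+\delta\,\cdot)/\omega(\delta)$. Then $\|v\|_\beta\le C$ and $|L_\delta v|\le C$ in $B_1$. Lemma 5 gives
$$|\nabla u(x)-\nabla u(x')|\le C\omega(\delta)\big(|x-x'|/\delta\big)^\beta\le C\omega(|x-x'|).$$
Since $\nabla g$ is bounded and Lipschitz, (a) follows.

### Step 7. Proof of (d)

We use the one-sided representation of [MS, Su, CST]. Let $I$ be the infimum of $e\cdot X$ up to an independent exponential time of rate $r$. Put
$$g(x)=-E\tanh(x\cdot e+I),\qquad \widehat V(x)=E\big(-\tanh(x\cdot e+I)\big)_+.$$
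Then $\|g\|\le C$ and $\widehat V\ge g$. The function $\widehat V$ is $r$-excessive, because it is the expected supremum of a nonnegative function along the killed path. By the strong Markov property, it is also the payoff of stopping on entering $\{x\cdot e\le0\}$. So $V=\widehat V$, and $u(x)=E\tanh\big((x\cdot e+I)_+\big)$.

Thus $\nabla u(0)=0$, while for $0<t\le1$,
$$\partial_eu(te)\ge\cosh^{-2}(1)\,P(I>-t)\ge\cosh^{-2}(1)\,(1\wedge r)\,W_e(t).$$
The last step uses $1-e^{-r\tau}\ge(1\wedge r)(1-e^{-\tau})$. The contribution of $\nabla g$ is $O(t)$, which is negligible by (6). This completes the proof of Theorem 1. ∎

## 7. Proofs of the corollaries

**Proof of Corollary 2.** (i) There is no Gaussian part, since $\alpha<2$. For small $\rho$,
$$h_e(\rho):=\int\Big(1\wedge\frac{(y\cdot e)^2}{\rho^2}\Big)d\nu\asymp\rho\int_0^{1/\rho}\Psi(se)\,ds\asymp\rho^{-\alpha}.$$
Also, for $N\ge1$,
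$$h_e(N\rho)-N^{-2}h_e(\rho)\le\nu\{|y\cdot e|>\rho\}\le h_e(\rho).$$
Taking $N$ large and using symmetry gives (E).

Let $I=\inf_{s\le T}e\cdot X_s$. The Baxter–Donsker formula for symmetric processes [BD, KMR] states that
$$Ee^{\lambda I}=\exp\Big(-\frac1\pi\int_0^\infty\frac{\lambda\log(1+\Psi(se))}{\lambda^2+s^2}\,ds\Big).$$
We have $1+\Psi(se)\asymp(1+s^2)^{\alpha/2}$ and $\frac1\pi\int_0^\infty\frac{\lambda\log(1+s^2)}{\lambda^2+s^2}ds=\log(1+\lambda)$. Hence $Ee^{\lambda I}\asymp(1+\lambda)^{-\alpha/2}$. By (6), $Ee^{I/t}=\int_0^\infty e^{-s}W_e(st)\,ds\asymp W_e(t)$, which proves (i).

(ii) Here $\mathcal A\in\mathcal L$ by scaling. Put $p=\alpha P(e\cdot X_1<0)$. The function $t_+^p$ is a multiple of the renewal function of the descending ladder height of $e\cdot X$. It is therefore harmonic for $e\cdot X$ on $(0,\infty)$ [Si]. Lemma 6(b) gives $p\le\gamma_1$.

Apply Lemma 8 in the half-ball, with $\sigma=0$, to $(x\cdot e)_+^p$ and $W_e(x\cdot e)/W_e(1)$, in both orders. This gives $W_e(t)\asymp t^p$, uniformly in $e$. ∎

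**Proof of Corollary 3.** Put $\ell=1-\sum_ie^{x_i}$ and $g=\phi(\ell)$. Here $\phi$ is smooth, $\phi(t)=t$ for $t\ge0$, $\phi\le0$ for $t\le0$, and $\phi$ is constant for $t\le-1$. Then $\|g\|<\infty$. Since $r>0$, a negative payoff can be made arbitrarily small by waiting. So $g$ and $\ell_+$ have the same value function, and Theorem 1 applies. By Lemma 4(b), $V>0$. Hence $\Sigma=\{V\le\ell\}\subset\{\ell>0\}$.

As a function of the prices $(e^{x_i})_i$, $V$ is convex, so $\Sigma$ is convex in these coordinates. A supporting hyperplane shows that each $z\in\partial\Omega$ lies on the boundary of a ball $B=B_R(x_0)\subset\Omega$.

Each process $e^{-rt+X_t^i}$ is a supermartingale, so $V$ is $1$-Lipschitz in each price. Hence every term of
$$v=\sum_i\partial_i(V-\ell)=\sum_i(\partial_iV+e^{x_i})$$
is nonnegative. In $\Omega$ we have $(\mathcal A-r)\partial_iV=0$ and $(\mathcal A-r)e^{x_i}\le0$. Multiply $v$ by a compactly supported cutoff with values in $[0,1]$, equal to one near $\overline B$. The new $v$ is bounded and nonnegative, and $(\mathcal A-r)v\le0$ in $B$. It cannot vanish identically in $B$, because $V-\ell$ is positive there and zero at $z$. By Lemma 4(b), $v>0$ in $B$.

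Let $\zeta=(R^2-|x-x_0|^2)_+^{\gamma_1}$. At a point $z'\in\partial B$ with inner normal $e$,
$$(2R\delta)^{-\gamma_1}\zeta(z'+\delta y)=\Big(y\cdot e-\frac{\delta|y|^2}{2R}\Big)_+^{\gamma_1}.$$
As $\delta\to0$, this tends to $(y\cdot e)_+^{\gamma_1}$ in $\|\cdot\|_\beta$ and in $C^2$ near $e$. By Lemma 6(a) and (1), $(\mathcal A-r)\zeta>0$ in a thin shell inside $\partial B$.

Choose $\theta>0$ with $v\ge\theta\zeta$ outside this shell. By Lemma 4(a), $v-\theta\zeta$ cannot have a negative minimum in the shell. So $v\ge\theta\zeta$ everywhere. Near $z$ we have $v=\sum_i\partial_iu$, so $|\nabla u(z+x)|$ is not $O(|x|^\beta)$ for any $\beta>\gamma_1$. By Theorem 1(c), $z$ is regular. ∎
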